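\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\Cc}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Surface Tension and Ground States]{Surface Tension and Ground States of Ferromagnetic Energies at Arbitrary Disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study entire minimizers of interface energies
\[
\mathcal H^\omega(A)=\sum_{(X,Y)\in\partial A}J^\omega(X,Y),\qquad A\subseteq\Z^d,
\]
where the couplings are uniformly elliptic local functions of independent random variables. There is no assumption of weak disorder or of symmetry. We prove that, if $d\ge4$, every face of the Wulff shape of dimension at least three produces a stationary family of plane-like ground states. We also prove that, above an absolute dimension, non-constant ground states exist unless the surface area measure of the Wulff shape is both non-atomic and carried by a set of Hausdorff dimension zero.
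\end{abstract}

\section{Introduction}

\subsection{Overview}
For $A\subseteq\Z^d$, let $\partial A$ be the set of nearest-neighbor pairs $(X,Y)$ with $X\in A$ and $Y\notin A$. The formal sum
\begin{equation}\label{E:energy}
\mathcal H^\omega(A)=\sum_{(X,Y)\in\partial A}J^\omega(X,Y)
\end{equation}
is the energy of the disordered Ising ferromagnet. It is the sharp-interface counterpart of the Van der Waals-Cahn-Hilliard functional in a random medium. A set $A$ is a \emph{ground state} if no finite modification lowers its energy. It is \emph{non-constant} if $A\ne\emptyset,\Z^d$.

Such energies homogenize to an anisotropic perimeter with a deterministic surface tension. This goes back to Kesten \cite{Kes} for minimal cutsets. In stationary ergodic media, it is due to Alicandro, Cicalese, and Ruf \cite{ACR} for spin systems and to Morfe \cite{Mor} for diffuse interfaces. Every half-space minimizes the limiting energy. Homogenization does not say whether \emph{any} infinite interface minimizes the microscopic one.

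In periodic media, Caffarelli and de la Llave \cite{CL} constructed plane-like minimizers in every direction. Chambolle, Goldman, and Novaga \cite{CGN} related the gaps between such minimizers to the singularities of the surface tension. The existence of plane-like minimizers in random media is raised in \cite{Mor}, and for \eqref{E:energy} even the existence of a non-constant ground state is a long-standing question \cite{New,Wehr}. When $d=2$, it is the problem of bigeodesics, which a recent preprint \cite{OAI} excludes for independent non-atomic couplings.

The closest earlier result is due to Bassan, Gilboa, and Peled \cite{BGP}, following work of Bovier and K\"ulske \cite{BK} on a solid-on-solid model. They constructed non-constant ground states for $d\ge4$ when the couplings are independent, non-atomic, and weakly disordered: the width of their law, divided by the bottom of its support, must be at most $c\sqrt d/\log d$. For a harmonic model with an exact shear symmetry, Dembin, Elboim, Hadas, and Peled \cite{DEHP} proved that surfaces of dimension at least five are localized. For models without disorder, the relations between facets, step free energy, and rigidity are discussed in \cite{BEF}, and recent rigidity results appear in \cite{AGP,JL}.

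Here we use neither a small parameter nor a symmetry. We obtain ground states from the geometry of the surface tension alone, both where the Wulff shape is flat and where it is not.

\subsection{Assumptions}
Let $\omega=(\omega_X)_{X\in\Z^d}$ be independent and uniform on $[0,1]$, and let $(\tau_X\omega)_Y=\omega_{X+Y}$. We assume that
\[
J^\omega(X,X+e_i)=J^\omega(X+e_i,X)=J_i(\tau_X\omega),
\]
where the measurable functions $J_1,\dots,J_d$ satisfy the following conditions:
\begin{itemize}
\item[(i)] Each $J_i$ depends on finitely many coordinates.
\item[(ii)] $0<\lambda\le J_i\le\Lambda<\infty$.
\end{itemize}
The range of dependence and the contrast $\Lambda/\lambda$ are arbitrary, and the laws may have atoms.

\subsection{Main results}
Let $\tilde\varphi$ be the surface tension, that is, the limiting minimal energy per unit area with half-space boundary data, extended one-homogeneously. Its Wulff shape is
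\[
W=\{p\in\R^d\mid p\cdot\nu\le\tilde\varphi(\nu)\text{ for all }\nu\}.
\]
The face of $W$ with outer normal $\nu$ is the subdifferential $\partial\tilde\varphi(\nu)$.

\begin{theorem}\label{T:face}
Let $d\ge4$ and $\nu\ne0$, and suppose that $\partial\tilde\varphi(\nu)$ has dimension at least three. Then there is a $\psi\in L^1(\Pp)$ such that, with probability one, all the sets
\[
A_t=\{X\in\Z^d\mid \nu\cdot X+\psi(\tau_X\omega)\le t\},\qquad t\in\R,
\]
are non-constant ground states.
\end{theorem}

These ground states are ordered and satisfy $A_t(\tau_X\omega)=A_{t+\nu\cdot X}(\omega)-X$. They are plane-like in the mean. Indeed, if $\nu_i\neq0$, then on any line parallel to $e_i$ the expected number of sites where $A_t$ differs from $\{\nu\cdot X\le t\}$ is at most $2+2\E|\psi|/|\nu_i|$. In particular, for $d\ge4$ every facet of $W$ gives rigid interfaces, however strong the disorder.

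The second theorem treats Wulff shapes that need not have flat pieces. Let $S_W$ be the surface area measure of $W$, the image of the area measure on $\partial W$ under the Gauss map.

\begin{theorem}\label{T:dimension}
There is an absolute constant $d_0\ge4$ with the following property. If $d\ge d_0$ and $S_W$ is not carried by a set of Hausdorff dimension zero, then non-constant ground states exist with probability one.
\end{theorem}

The atoms of $S_W$ are the normals of the facets of $W$. The two theorems therefore combine as follows.

\begin{corollary}\label{C:main}
If $d\ge d_0$, then non-constant ground states exist with probability one unless $S_W$ is both non-atomic and carried by a set of Hausdorff dimension zero.
\end{corollary}

For example, it suffices that some non-empty relatively open part of $\partial W$ be of class $C^2$, whether or not it is curved. On such a part, the Gauss map is either locally constant or has a non-zero differential somewhere.

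These results stop short of an unconditional existence theorem, since we have not been able to exclude the exceptional Wulff shapes in Corollary \ref{C:main}. The value of $d_0$ given by the proof is very large. We treat only the lattice energy \eqref{E:energy}, and not the diffuse interface functional.

Both proofs use the same mechanism. Points of $W$ are the means of stationary divergence-free flows bounded by $J$. The difference of two such flows drives a random walk. If both flows nearly calibrate an interface, the walk rarely crosses it. On the other hand, the large-scale shape of the interface has little entropy. A sparse change of the medium makes that shape \emph{independent} of the medium, while the interface remains nearly minimal. The interface is then confined by walks that know nothing about its shape, and this forces the shape to have still less entropy.

The count is as follows. Entropy $s$ per unit area costs energy $\sqrt s$, so walks can be followed for a time $s^{-1/2}$. Walks in three independent directions then leave entropy about $s^{3/2}$, and the argument can be iterated. For Theorem \ref{T:dimension}, a related iteration shows that interfaces with different slopes overlap little. A second moment estimate then shows that together they fill a positive fraction of space.

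The comparison of coarse-grained entropy with concentration originates in the theory of the random field Ising model \cite{IM,FFS,DZ} and is central to \cite{BGP}. We implement it with Marton's transportation inequality \cite{Mar}. Calibrations and level sets of correctors are used in the periodic theory \cite{CT,CGN}. The overlap count is modeled on C\'ordoba's argument for Kakeya sets \cite{Cor}.

\subsection{Organization of the paper}
Section \ref{S:notation} fixes notation. Section \ref{S:flows} introduces flows, interfaces, and walks. Theorem \ref{T:face} is proved in Section \ref{S:faces}. Section \ref{S:flat} contains the flatness estimates that lead to Theorem \ref{T:dimension} in Section \ref{S:existence}. Two lemmas on entropy are stated and proved in Appendix \ref{A:entropy}.

\section{Notations}\label{S:notation}

\subsection{Geometry and constants}
Set $n=d-1$ and write $X=(x,y)\in\Z^n\times\Z$. The horizontal part of $D\in\Z^d$ is $\bar D\in\Z^n$. After permuting and reflecting coordinates and rescaling, we write normals as $\nu=(-\theta,1)$. Constants $c,C$, and those implicit in $\lesssim$, may depend on $d$, on the medium, and on a bound for $|\theta|$. A \emph{dyadic} number is a power of two.

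\subsection{Stationary fields}
Let $t$ be uniform on $[0,1)$. The \emph{height} of $X$ is $\zeta(X)=\nu\cdot X-t$. We also take two uniformly translated nested dyadic partitions of $\Z^d$. One is the \emph{grid}, whose cells are called cubes. The other is the \emph{tiling}, whose cells are called tiles. These objects and $\omega$ are independent.

A vector $x\in\Z^n$ acts by recentering everything at $(x,\lfloor\theta\cdot x+t\rfloor)$ and replacing $t$ by the fractional part of $\theta\cdot x+t$. This preserves heights and probabilities. Every extension of the probability space will carry this action.

A \emph{field} is a random function on $\Z^d$ that is covariant under the action. We write
\[
\av{F}=\E\sum_{y\in\Z}F(0,y),\qquad \av{F,F_1}=\av{FF_1},\qquad \|F\|^2=\av{F^2}.
\]
The functional $\av{\cdot}$ is invariant under all translations $F\mapsto F(\cdot+D)$, $D\in\Z^d$. Thus a square-integrable field has a spectral measure, and Fourier multipliers act on it. The same holds for \emph{horizontal fields} $g(x)$, for which $\av g=\E g(0)$ and $\|g\|^2=\E g(0)^2$.

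\subsection{Factors and weights}
A \emph{factor} $\G$ is a $\sigma$-algebra generated by $t$, the grid, and a discrete horizontal field. It has \emph{entropy at most $s$} if the Shannon entropy of that field on $[0,L)^n$, given $t$ and the grid, is at most $(s+o(1))L^n$. Conditional expectation on a factor commutes with translations, and hence with Fourier multipliers. The tiling will always be independent of all factors, interfaces, and environments.

For dyadic $R$, let $\F_R$ be generated by the tiling and by $\omega$ in the tile of side $R$ containing the origin. These $\sigma$-algebras increase with $R$. A \emph{weight of range $R$} is a non-negative $\F_R$-measurable variable $V$. Recentering at $X$ turns it into a field $V(X)$.

Lemma \ref{L:decouple} associates with a factor $\G$ a copy $\omega'$ of the environment that is independent of $\G$ and close to $\omega$. A prime, as in $V'$, always means evaluation in $\omega'$ with the same tiling.

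\section{Flows and interfaces}\label{S:flows}

\subsection{Duality}
A \emph{flow} is an antisymmetric, divergence-free function on oriented edges of the form $z(X,X+e_i)=z_i(\tau_X\omega)$, with $|z_i|\le J_i$. Its mean is the vector $(\E z_i)_i$. Put $\partial_i\psi=\psi\circ\tau_{e_i}-\psi$ and
\[
\mathcal I(\psi)=\sum_{i=1}^d\E\big[J_i|\nu_i+\partial_i\psi|\big].
\]
Then
\begin{equation}\label{E:duality}
\tilde\varphi(\nu)=\inf_{\psi\in L^\infty}\mathcal I(\psi)=\max\{p\cdot\nu\mid p\text{ is the mean of a flow}\}.
\end{equation}
The second equality is the Hahn-Banach formula for the distance from $\nu$ to the space of gradients in a weighted $L^1$ space.

For the first, consider the half-space boundary problem over $[0,L)^n$. Its minimal energy is at least the flux of any flow through the boundary of the half-space, which has expectation $p\cdot\nu L^n+O(L^{n-1})$. Conversely, by the coarea formula, the set $\{\zeta(X)+\psi(\tau_X\omega)\le0\}$ gives a competitor of expected energy $\mathcal I(\psi)L^n+O(L^{n-1})$. The means of flows form a compact convex set, so by \eqref{E:duality} this set is $W$.

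\subsection{Interfaces}
An \emph{interface of thickness $\ell$} is a random set $A$ such that $f=\one_A$ is a field and $\{\zeta\le-\ell\}\subseteq A\subseteq\{\zeta\le\ell\}$. For a covariant function $b$ on edges, set
\[
\av{b;\partial A}=\Big\langle\sum_Yb(X,Y)\one\{(X,Y)\in\partial A\}\Big\rangle .
\]
The \emph{excess} of $A$ is $\av{J;\partial A}-\tilde\varphi(\nu)$. We only use interfaces of excess at most one, so $\av{1;\partial A}\lesssim1$.

If a bounded field $F$ agrees with $\one\{\zeta\le0\}$ outside a slab, then
\begin{equation}\label{E:meanslope}
\av{F-F(\cdot+e_i)}=\nu_i .
\end{equation}
If $z$ is a flow of mean $p$, summation by parts against $f-\one\{\zeta\le0\}$ gives
\begin{equation}\label{E:flux}
\av{z;\partial A}=p\cdot\nu .
\end{equation}

We call $A$ \emph{regular} if it satisfies the following density estimates. In the box of radius $R\ge1$ about any endpoint of an edge of $\partial A$, both $A$ and $A^c$ have at least $cR^d$ sites, and $\partial A$ has at most $CR^n$ edges.

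\begin{lemma}\label{L:slab}
If $\|\psi\|_\infty\le\ell$, there is a regular interface of thickness $\ell$ and excess at most $\mathcal I(\psi)-\tilde\varphi(\nu)$. The constants in the density estimates do not depend on $\ell$.
\end{lemma}

\begin{proof}
Minimize the energy among sets that lie between $\{\zeta\le-\ell\}$ and $\{\zeta\le\ell\}$ and agree with the former outside $[-L,L]^n\times\Z$. By submodularity, the smallest minimizer increases with the domain. Its limit $A$ is covariant, and it is minimal under finite changes that respect the two obstacles. Comparison with $\{\zeta+\psi\le0\}$ on large boxes bounds the excess.

Adding to $A$ the part of a box below the upper obstacle gives the bound on $\partial A$. Let $X\in A$. If the box of radius $R/2$ about $X$ meets the lower obstacle, the obstacle itself gives the volume bound. Otherwise, let $v(r)$ be the volume of $A$ in the box of radius $r\le R/2$. Removing this part of $A$ is admissible, so the isoperimetric inequality gives $v(r)^{1-1/d}\lesssim v(r+1)-v(r)$. Hence $v(R)\gtrsim R^d$. The complement is treated in the same way.
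\end{proof}

A cube is \emph{mixed} if it contains an endpoint of an edge of $\partial A$. For dyadic $K$, let $\Cc_K$ be the factor recording whether each cube of side $K$ is mixed, and if not, the value of $f$ on it. These factors decrease with $K$. Let $Z_K$ be the indicator of the union of the mixed cubes of side $K$.

\begin{lemma}\label{L:coarse}
If $A$ is regular, then $\av{Z_K}\lesssim K$ and $\Cc_K$ has entropy at most $CK^{-n}$. The entropy bound persists if one extra bit is recorded for each mixed cube.
\end{lemma}

\begin{proof}
By the density estimates and the relative isoperimetric inequality, at least $cK^n$ edges of $\partial A$ lie within distance $CK$ of each mixed cube. The mean number of mixed cubes per unit horizontal area is therefore at most $CK^{-n}$. Describe the cubes from the scale of the slab downward. Only children of mixed cubes need a description, so the entropy is at most $C\sum_{j\ge0}(2^jK)^{-n}$.
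\end{proof}

\subsection{From interfaces to correctors}
Let $\G$ have entropy at most $s$. Apply Lemma \ref{L:decouple} to the indicator of a bounded neighborhood of $\partial A$. This gives
\begin{equation}\label{E:newenergy}
\av{J';\partial A}\le\av{J;\partial A}+C\sqrt s .
\end{equation}

\begin{lemma}\label{L:corrector}
Let $\G$ have entropy at most $s$, and let $F=\E[f\mid\G]$. There is a $\psi$ with
\[
\E|\psi|\le\av{|f-F|},\qquad\mathcal I(\psi)\le\av{J;\partial A}+C\sqrt s .
\]
If $|f-F|\le Z$ for a $\G$-measurable field $Z$, then $\|\psi\|_\infty\le\av Z$.
\end{lemma}

\begin{proof}
Define $\psi$ by requiring $\E[\psi\Psi]=\av{(F-f)\Psi(\tau_X\omega')}$ for all bounded $\Psi$. The $L^1$ bound is immediate. The $L^\infty$ bound follows because $Z$ and $\omega'$ are independent. Independence and \eqref{E:meanslope} also give
\[
\E[(\nu_i+\partial_i\psi)\Psi]=\av{(f-f(\cdot+e_i))\Psi(\tau_X\omega')}.
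\]
Take $\Psi=J_i\operatorname{sign}(\nu_i+\partial_i\psi)$, sum over $i$, and use \eqref{E:newenergy}.
\end{proof}

\begin{corollary}\label{C:thin}
For every large dyadic $\ell$, there is a regular interface of thickness $C\ell$ and excess at most $C\ell^{-n/2}$.
\end{corollary}

\begin{proof}
By \eqref{E:duality} and Lemma \ref{L:slab}, there is a regular interface of excess at most $\ell^{-n/2}$. Apply Lemma \ref{L:corrector} with $\G=\Cc_\ell$ and $Z=Z_\ell$, and then apply Lemma \ref{L:slab} again.
\end{proof}

\subsection{Walks}
Two flows $z^0,z^1$ with means $p^0,p^1$ define a \emph{walk}. It jumps from $X$ to a neighbor $Y$ with probability $(z^1-z^0)_+(X,Y)/(4d\Lambda)$, and otherwise stays put. The transition matrix is doubly stochastic. There is thus a two-sided path $(\gamma_s)_{s\in\Z}$ with $\gamma_0=0$, and the joint law of the medium, the tiling, and the path is invariant under re-rooting at any fixed time. The mean step is $(p^1-p^0)/(4d\Lambda)$.

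We say that the walk has \emph{deficit at most $\delta$} if $\tilde\varphi(\nu)-p^i\cdot\nu\le\delta$ for $i=0,1$. On every oriented edge, $|z^1-z^0|\le2J-z^0-z^1$. Counting measure is invariant for the walk, so for any sets $A$ and $Q$,
\begin{equation}\label{E:cross}
\sum_{X\in Q}P^\omega_X\big(\gamma\text{ crosses }\partial A\text{ during }[-T,T]\big)\lesssim T\sum_{\substack{e\in\partial A\\ \operatorname{dist}(e,Q)\le T}}(2J-z^0-z^1)(e).
\end{equation}

Equip the time axis with an independent, uniformly translated, nested dyadic partition into \emph{blocks}. A \emph{pairing of length $T$} is a symmetric function $\mathsf c(s,s_1)\ge0$ that is covariant under re-rooting and vanishes unless $s$ and $s_1$ lie in the same block of length $T$. It may depend on the medium, the tiling, the path, and the blocks. Its row sum is $w=\sum_s\mathsf c(0,s)$. The formula
\[
\kappa^0(0,D)=\E\Big[\sum_s\mathsf c(0,s)\one\{\gamma_s=D\}\;\Big|\;\omega,\text{tiling}\Big]
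\]
defines a covariant kernel, which is symmetric by re-rooting. We need a version of finite range.

\begin{lemma}\label{L:kernel}
Suppose that $w\le\bar w$ and that the walk has deficit at most $\delta$. For dyadic $R\ge T$, there is a symmetric covariant kernel $\kappa\ge0$ with the following properties.
\begin{itemize}
\item[(i)] $\kappa(0,\cdot)\le\E[\kappa^0(0,\cdot)\mid\F_R]$, with equality outside an event of probability at most $CT/R$.
\item[(ii)] If $A$ is regular with excess at most $\delta$, and $\G\supseteq\Cc_K$ has entropy at most $s$, then
\[
\Big\langle\sum_Y\kappa'(X,Y)|f(X)-f(Y)|\Big\rangle\lesssim\bar wT\big(\delta+\sqrt s+K/R\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Suppose $X$ and $Y$ lie in the same tile of side $R$, at distance more than $T+C$ from its complement. Then let $\kappa(X,Y)$ be the conditional expectation of $\kappa^0(X,Y)$ given the tiling and the medium in that tile. Otherwise set $\kappa(X,Y)=0$. This gives (i).

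Define $\tilde z^i$ by conditioning $z^i(X,X+e_l)$ on the tiling and the medium in the tile of $X$. Take conditional expectations in \eqref{E:cross} for a fixed set $A$, and then evaluate in $\omega'$. The left side of (ii) is at most
\[
C\bar wT\big(\av{2J'-(\tilde z^0)'-(\tilde z^1)';\partial A}+C/R\big),
\]
where $C/R$ accounts for edges near the boundaries of tiles.

Let $F=\E[f\mid\Cc_K]$. By independence and \eqref{E:meanslope}, the flux of $(\tilde z^i)'$ computed with $F$ in place of $f$ is $p^i\cdot\nu$. The divergence of $\tilde z^i$ is bounded and vanishes away from the boundaries of tiles. Since the tiling is independent of $(f,F)$, replacing $F$ by $f$ changes the flux by at most $C\av{|f-F|}/R\lesssim K/R$. Now use \eqref{E:newenergy}.
\end{proof}

\section{Faces of the Wulff shape}\label{S:faces}

In this section, $\partial\tilde\varphi(\nu)$ has dimension at least three, and constants may depend on the walks chosen below. Theorem \ref{T:face} will follow from the next statement.

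\begin{prop}\label{P:rigid}
There is a $C_*<\infty$ such that, for each $s>0$, there are an interface of excess at most $s$ and a factor $\G$ of entropy at most $s$ with $\|f-\E[f\mid\G]\|\le C_*$.
\end{prop}

\subsection{Three transversal kernels}
Four affinely independent points of the face give three walks of deficit zero with linearly independent mean steps. By the ergodic theorem, each walk has a random velocity $\lim_{|s|\to\infty}\gamma_s/s$, whose expectation is the mean step. The supports of the laws of these velocities therefore contain linearly independent vectors $v_1,v_2,v_3$. For each $a$, fix a walk whose velocity has $v_a$ in its support.

Choose $\epsilon>0$ such that $|\sum_as_av_a|\ge2\epsilon\sum_a|s_a|$ for all real $s_1,s_2,s_3$. If $C_0$ is large, the variables
\[
w^a=\one\{|\gamma_s-sv_a|\le\epsilon|s|+C_0\text{ for all }s\in\Z\}
\]
have means at least $2c_0$ for some $c_0>0$. Define
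\[
\beta^a_R=\E[w^a\mid\F_R],\qquad V^a_R=c_0\one\{\beta^a_r\ge c_0\text{ for all dyadic }r\le R\}.
\]
The weights $V_R^a$ decrease with $R$, and $V^a_R\le\beta^a_R$. Optional stopping gives $\E V^a_R\ge c_0^2$.

Given dyadic $T\le R$, put $\hat w=w^aV^a_R/\beta^a_R\le1$, with $0/0=0$. Let $\hat w_s$ be its value after re-rooting at time $s$. On each block of length $T$, use the pairing
\[
\mathsf c(s,s_1)=\hat w_s\hat w_{s_1}\Big/\sum_{\text{block}}\hat w .
\]
Let $\kappa_a$ be the kernel of Lemma \ref{L:kernel}, with mass added on the diagonal so that its row sum is exactly $V^a_R$. Write $\hat\kappa(k)=\sum_D\kappa(0,D)e^{ik\cdot D}$. Re-rooting within the block gives
\[
M_a(k):=\E\hat\kappa^0_a(k)=\E\bigg[\hat w_0\bigg|\frac{\sum_{\text{block}}\hat w_se^{ik\cdot\gamma_s}}{\sum_{\text{block}}\hat w_s}\bigg|^2\bigg]\in[0,1].
\]
By Jensen's inequality and Lemma \ref{L:kernel}(i),
\begin{equation}\label{E:symbol}
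\E|\hat\kappa_a(k)|^2\le M_a(k)+CT/R .
\end{equation}

We also have, for normalized Lebesgue measure on the torus,
\begin{equation}\label{E:volume}
\int M_1M_2M_3\,dk=\sum_{D_1+D_2+D_3=0}\ \prod_a\E\kappa^0_a(0,D_a)\lesssim T^{-3}.
\end{equation}
Indeed, if three paths with $w^a=1$ satisfy $\sum_a\gamma^a_{s_a}=0$, then $\epsilon\sum_a|s_a|\le3C_0$. Moreover, $\E\,\mathsf c(0,s)\le\E[\hat w_0/\sum_{\text{block}}\hat w]\le1/T$ for each $s$.

\subsection{Removing the entropy}

\begin{proof}[Proof of Proposition \ref{P:rigid}]
Let $L_0$ be large and put $L_{j+1}=L_j^{1.01}$. Let $T_j$, $K_j$, $r_j$, $R_j$ be the dyadic roundings of
\[
L_j,\qquad L_j^{3/4},\qquad L_j^{1/(2d)},\qquad L_j^2,
\]
respectively. Fix a number of steps $j_*$ and a regular interface of excess at most $L_{j_*}^{-2}$.

\textbf{Step 1: the factors.}
We construct decreasing factors $\G_j\supseteq\Cc_{K_j}$ of entropy at most $L_j^{-2.1}$. Write
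\[
\E_j=\E[\,\cdot\mid\G_j],\quad\Pi_j=\E_j-\E_{j+1},\quad F_j=\E_jf,\quad\Delta_j=F_j-F_{j+1},\quad N=1+\|f-F_{j_*}\|.
\]
For $k\le j\le j_*$, the fields $f-F_j$ and $F_k-F_j$ have norm at most $N$.

Since $n\ge3$, we can start with $\G_0=\Cc_{K_0}$. Given $\G_j$, use the kernels above with $T=T_j$ and $R=R_j$. Apply Lemma \ref{L:encode} to the factor $\Cc_{K_{j+1}}$ with
\[
Z=Z_{K_{j+1}},\qquad\phi=ZF_j,\qquad M=L_j^{0.06}M_1M_2M_3,\qquad\varepsilon=L_j^{-0.01},
\]
and call the resulting factor $\G_{j+1}$. It is contained in $\G_j$. By \eqref{E:volume}, its entropy is at most
\[
CL_{j+1}^{-9/4}+CL_j^{-3+0.06+0.7575+0.02}\log L_j\le L_{j+1}^{-2.1}.
\]
Where $Z=0$, the field $F_j$ is already $\Cc_{K_{j+1}}$-measurable. Hence $\Delta_j=\phi-\E_{j+1}\phi$, and
\begin{equation}\label{E:unseen}
\av{\Delta_j,M\Delta_j}^{1/2}\lesssim L_j^{-0.01}N .
\end{equation}
At every frequency, either $M\ge1$ or $M_a<L_j^{-0.02}$ for some $a$.

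We will use one consequence of \eqref{E:local} repeatedly. Let $\omega'$ be associated with $\G_j$, let $V\le1$ have range at most $r_j$, and let $u$ be a field with $|u|\le1$ and $\|u\|\le N$. Then
\begin{equation}\label{E:swap}
\av{|u|\,|V-V'|}\lesssim L_j^{-1/2}N,\qquad\|(V-V')u\|\lesssim L_j^{-1/4}N .
\end{equation}

\textbf{Step 2: one scale.}
Fix $a$ and drop it from the notation for $V$ and $\kappa$. Let $\phi_j$ be the spectral projection of $\Delta_j$ on $\{M_a<L_j^{-0.02}\}$. It is real and $\G_j$-measurable, and $\E_{j+1}\phi_j=0$. Let $\omega'$ be associated with $\G_j$.

The field $V'_{R_j}f-\kappa'f$ is bounded by one. By Lemma \ref{L:kernel}(ii), its norm is at most $CL_j^{-1/40}$. Averaging over $\omega'$ and the tiling turns $(V'_{R_j}-\kappa')F_{j+1}$ into a $\G_{j+1}$-measurable field. By independence, it is therefore orthogonal to $\phi_j$. Since $\kappa$ is symmetric, we obtain
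\[
\big|\av{\phi_j,V'_{R_j}(f-F_{j+1})}\big|\le\|\kappa'\phi_j\|N+CL_j^{-1/40}\|\phi_j\|.
\]
Independence also shows that $\|\kappa'\phi_j\|^2$ is the integral of $\E|\hat\kappa|^2$ against the spectral measure of $\phi_j$. So $\|\kappa'\phi_j\|\lesssim L_j^{-0.01}\|\phi_j\|$ by \eqref{E:symbol}. Finally, $\av{\phi_j,V'_{R_j}\Delta_j}=(\E V_{R_j})\|\phi_j\|^2$. Thus
\[
c_0^2\|\phi_j\|\le\big\|\Pi_j[V'_{R_j}(f-F_j)]\big\|+CL_j^{-0.01}N .
\]

Put $\epsilon_j=\E(V_{r_j}-V_{R_j})$. By independence and the conditional Cauchy-Schwarz inequality, replacing $V'_{R_j}$ by $V'_{r_j}$ costs at most $\epsilon_j^{1/2}N$. Using \eqref{E:swap} to return to $\omega$, we find
\begin{equation}\label{E:onescale}
\|\phi_j\|\lesssim\big\|\Pi_j[V_{r_j}(f-F_j)]\big\|+(\epsilon_j^{1/2}+L_j^{-0.01})N .
\end{equation}
Let $\epsilon_*=\E V_{r_0}-\lim_{R\to\infty}\E V_R$, which tends to zero as $L_0\to\infty$. The intervals $[r_j,R_j]$ have bounded overlap, so $\sum_j\epsilon_j\lesssim\epsilon_*$.

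\textbf{Step 3: summation over scales.}
Put $U_0=V_{r_0}$ and $U_k=V_{r_{k-1}}-V_{r_k}\ge0$. Then $V_{r_j}=U_0-\sum_{k=1}^jU_k$. For $l\ge k$, independence gives $\E_{l+1}[U_k'\Delta_l]=0$ when $\omega'$ is associated with $\G_l$. By \eqref{E:swap},
\[
\|\E_{l+1}[U_k\Delta_l]\|\lesssim L_l^{-1/4}N .
\]
Write $f-F_j=f-F_k+\sum_{k\le l<j}\Delta_l$. The projections $\Pi_j$ are mutually orthogonal, so
\begin{equation}\label{E:bessel}
\Big(\sum_{k\le j<j_*}\big\|\Pi_j[U_k(f-F_j)]\big\|^2\Big)^{1/2}\le\big\|\E_k[U_k(f-F_k)]\big\|+CL_k^{-1/4}N .
\end{equation}
For $k=0$, the first term on the right is at most $\|f-F_0\|\lesssim K_0^{1/2}$.

For $k\ge1$, use \eqref{E:swap} to pass to the environment associated with $\G_k$ and back. The conditional Cauchy-Schwarz inequality and independence give
\begin{align*}
\big\|\E_k[U_k(f-F_k)]\big\|&\le(\E U_k)^{1/2}\av{U_k(f-F_k)^2}^{1/2}+CL_k^{-1/4}N,\\
\av{U_k(f-F_k)^2}&\le2\av{U_k(f-F_{j_*})^2}+2(\E U_k)N^2+CL_k^{-1/2}N .
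\end{align*}
In the second line we used that $F_k-F_{j_*}$ is $\G_k$-measurable. Since $\sum_{k\ge1}U_k\le1$, the second line sums over $k\ge1$ to at most $CN^2$. Since $\sum_{k\ge1}\E U_k\le\epsilon_*$, the first line then sums to at most $C(\epsilon_*^{1/2}+L_0^{-1/4})N$.

Insert these bounds in \eqref{E:bessel} and \eqref{E:onescale}, add over $a$, and use \eqref{E:unseen}. The result is
\[
N\le1+\|f-F_0\|+\Big(\sum_{j<j_*}\|\Delta_j\|^2\Big)^{1/2}\le CK_0^{1/2}+o(1)N,
\]
where $o(1)\to0$ as $L_0\to\infty$, uniformly in $j_*$ and in the interface. The number $N$ is finite because the interface lies in a slab. Fix $L_0$ so that the last term can be absorbed, and let $j_*\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:face}]
If $F=\E[f\mid\G]$, then $\av{|f-F|}=2\av{F(1-F)}=2\|f-F\|^2$. Proposition \ref{P:rigid} and Lemma \ref{L:corrector} therefore give a sequence $\psi_j$, bounded in $L^1$, with $\limsup_j\mathcal I(\psi_j)\le\tilde\varphi(\nu)$. By Koml\'os's theorem \cite{Kom}, the Ces\`aro means of a subsequence converge almost surely to some $\psi\in L^1$. Convexity and Fatou's lemma give $\mathcal I(\psi)\le\tilde\varphi(\nu)$.

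Let $z$ be a flow with mean in $\partial\tilde\varphi(\nu)$. Then $\sum_i\E[z_i(\nu_i+\partial_i\psi)]=\tilde\varphi(\nu)$, so $z_i(\nu_i+\partial_i\psi)=J_i|\nu_i+\partial_i\psi|$ almost surely. Thus $z=J$ on $\partial A_t$ for all $t$ at once. A finite modification of $A_t$ does not change the flux of $z$, and $z\le J$. Hence it cannot lower the energy.

By recurrence, $\psi(\tau_{ye_d}\omega)$ stays bounded along some sequences $y\to+\infty$ and $y\to-\infty$. Every $A_t$ is therefore non-constant.
\end{proof}

\section{Flatness of interfaces}\label{S:flat}

From now on, $m=10^4$ and $n\ge2m$. Write the upper boundary of $W$ as the graph of a concave function $\Gamma$. Fix a ball $B\subseteq\R^n$ of volume at most one whose closure lies in the interior of the domain of $\Gamma$. By Alexandrov's theorem, $\Gamma$ is twice differentiable at almost every $\xi\in B$. Fix such a $\xi$, and set $p=(\xi,\Gamma(\xi))$ and $\theta=\nabla\Gamma(\xi)$. Constants in this section may depend on $\xi$.

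Let $A$ be the interface of Corollary \ref{C:thin}. No constant will depend on $\ell$. Let $h(x)$ be the largest height of a site of $A$ over $x$. Let $O_K(x)$ be one plus the largest difference of heights between endpoints of edges of $\partial A$ lying over the ball of radius $K$ about $x$.

We identify a site of height $\zeta$ with the interval $(\zeta-1,\zeta]$. Fields then become functions on $\Z^n\times\R$, and $\av F=\E\int F(0,\zeta)\,d\zeta$. Translation by $D$ becomes translation by $(\bar D,\nu\cdot D)$. For a horizontal field $g$ and a weight $V$, put
\[
f_g=\one\{\zeta\le g(x)\},\qquad u_g=f-f_g,\qquad\Phi_V(g)=\av{V|u_g|\,|\zeta-g|}.
\]
The quantity $\Phi_1(g)$ plays the role of a mean square distance from the interface to the graph of $g$.

\subsection{Local oscillation}

\begin{lemma}\label{L:osc}
$\E O_K^3\lesssim K^3$. In particular, if $\G\supseteq\Cc_K$, then $\E|h-\E[h\mid\G]|^3\lesssim K^3$.
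\end{lemma}

\begin{proof}
Call a mixed cube of side $L$ \emph{steep} if two endpoints of edges of $\partial A$ within distance $C_1L$ of it have heights differing by at least $L$. Take $C_1$ so large that, for $L\ge K$, the event $L<O_K(0)\le2L$ forces a steep cube within horizontal distance $CL$ of the origin.

Let $z$ be a flow of mean $p$. We claim that, for large $L$, the following holds with probability at least $1/2$. Every set that obeys the density estimates and makes a given cube steep has $\sum(J-z)\ge cL^n$, the sum being over its boundary edges within distance $2C_1L$ of the cube.

Suppose not. Choose flows $z^q$ with means $q$ in a countable dense subset of $W$. By the ergodic theorem and Egorov's theorem, there is a sequence of counterexamples with $L\to\infty$ and $\sum(J-z)=o(L^n)$, along which $z$ and all the $z^q$, rescaled, converge weakly to their means. A subsequence of the rescaled sets converges in $L^1$ to a set $E$ of finite perimeter. For a test function $\chi\ge0$, summation by parts and the inequality $z^q-z\le J-z$ give in the limit
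\[
\int_E(q-p)\cdot\nabla\chi\le0 .
\]
The outer normal of $E$ thus lies in the normal cone of $W$ at $p$, which is the ray through $\nu$. So $\one_E$ is a monotone function of $\nu\cdot X$. The density estimates put the limits of both endpoints on the single hyperplane bounding $E$. This contradicts steepness and proves the claim.

Now let $\G$ be $\Cc_L$ together with the list of steep cubes. For $L\lesssim\ell$, Lemma \ref{L:coarse}, \eqref{E:flux}, and \eqref{E:newenergy} give $\av{J'-z';\partial A}\lesssim L^{-n/2}$. The list is independent of $\omega'$. By the claim, the mean number of steep cubes per unit area is at most $CL^{-n}L^{-n/2}$. Hence $\Pp(L<O_K\le2L)\lesssim L^{-n/2}$ for $L\ge K$, and this probability vanishes for $L\ge C\ell$. The moment bound follows. For the last statement, note that $\Cc_K$ determines $h$ up to $O_{CK}+CK$.
\end{proof}

\subsection{Approximation by a graph of small entropy}
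The important point in the next proposition is that the exponent of $\tau$ grows more slowly than $d$.

\begin{prop}\label{P:smooth}
There is an absolute constant $C_2$ such that the following holds for each $\epsilon>0$ and all sufficiently small $\delta$. Suppose that $A$ has excess at most $\delta$ and that $m$ walks have deficit at most $\delta$. Suppose also that the horizontal parts of their mean steps have an $m\times m$ minor of modulus at least $\tau\in[\delta^{2n},1/2]$. Then there are a factor $\G$ of entropy at most $\delta^{20}$ and a bounded $\G$-measurable horizontal field $g$ with
\[
1+\Phi_1(g)\le\delta^{-\epsilon}\tau^{-C_2\log d}.
\]
\end{prop}

\begin{proof}
Let $b=\lceil\log_2d\rceil$. Choose dyadic numbers $K_j$, $j\ge-b$, with $K_{j+1}=K_j^2$ and with $K_0$ comparable to $\delta^{-\epsilon/4}\tau^{-1}$. Let $j_*\ge0$ be the first index with $K_{j_*}^{-m}\le\delta^{20}$. It is bounded in terms of $\epsilon$, and constants in this proof may depend on $\epsilon$.

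\textbf{Step 1: times at which the walks are spread out.}
Take one independent copy of the medium, tiling, path, and blocks for each walk $a=1,\dots,m$. Let $\pi$ be the projection on the $m$ coordinates of the minor. On the product of the $m$ blocks of length $T_*=K_{j_*}^4$ containing time zero, consider the map
\[
(s_1,\dots,s_m)\longmapsto\sum_a\pi\gamma^a_{s_a}.
\]
It takes at least $c|\det|$ distinct values, where $\det$ is the determinant of the projected total displacements over the blocks. To see this when $\det\ne0$, interpolate the paths and repeat their increments periodically. This gives a map from $\R^m/T_*\Z^m$ to the torus generated by the displacements. The map is homotopic to an isomorphism, so it is onto. The image of one period therefore has volume at least $|\det|$, and it lies within distance $m$ of the values at integer times.

By independence, $\E|\det|\ge\tau T_*^m$. Select the lexicographically first preimage of each value, and let $\mathcal E_0$ be the event that $(0,\dots,0)$ is selected. Then $\Pp(\mathcal E_0)\ge c\tau$.

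For $-b\le j\le j_*+8$, let $\beta_{a,j}$ be the conditional probability of $\mathcal E_0$ given $\F_{K_j}$ in copy $a$. Since $\Pp(\mathcal E_0\cap\{\beta_{a,j}<x\})\le x$, all the $\beta_{a,j}$ exceed $c\tau$ on at least half of $\mathcal E_0$. By pigeonholing, there are numbers $x_{a,j}$ such that the event
\[
\mathcal E=\mathcal E_0\cap\{x_{a,j}\le\beta_{a,j}\le2x_{a,j}\text{ for all }a,j\}
\]
has probability $q\ge\Pp(\mathcal E_0)/\Xi$, where $\Xi=C(\log\frac1\delta)^C$. In particular, $1/q\le K_0$.

Let $V_{a,j}$ be the indicator that $x_{a,k}\le\beta_{a,k}\le2x_{a,k}$ for all $k\le j$. These weights decrease with $j$. Their means $q_{a,j}$ satisfy $q\le q_{a,j}\le\Pp(\mathcal E_0)/x_{a,j}$. Hence $w_a=q^{-1}\Pp(\mathcal E\mid\text{copy }a)$ satisfies
\begin{equation}\label{E:profile}
\E[w_a\mid\F_{K_j}]\le2\Xi V_{a,j}/q_{a,j}.
\end{equation}

\textbf{Step 2: the factors.}
Fix $j<j_*$, and put $K=K_j$, $T=K^4$, and $R=K_{j+8}=K^{256}$. Note that $\delta\le K^{-500}$. Consider the tuples of times in the product of the blocks of length $T$ at which $\mathcal E$ holds after re-rooting. On $\mathcal E$, choose one such tuple $(s_a)$ uniformly. The formula
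\[
\mathsf c_a(0,s)=q^{-1}\Pp(\mathcal E,\ s_a=s\mid\text{copy }a)
\]
defines a pairing with row sum $w_a\le K$. Let $\kappa_a$ be its kernel from Lemma \ref{L:kernel}, and set $\bar\kappa_a(D)=\E\kappa_a(0,D)$.

Let $M(k)$ be the characteristic function of $\sum_a\bar\gamma^a_{s_a}$ given $\mathcal E$. Re-rooting shows that it is an average of squared moduli, so $M\ge0$. By injectivity on the selected tuples, its integral is the conditional probability that $(s_a)=0$. This is at most $1/(qT^m)$. Moreover, $\bar\kappa_a$ is the conditional law of $\gamma^a_{s_a}$, up to a missing mass $CKT/R$. Since $1-M$ is half the mean of $|1-e^{ik\cdot\sum_a\bar\gamma^a_{s_a}}|^2$, it follows that
\begin{equation}\label{E:partition}
1\le2M(k)+2m\sum_a\sum_D\bar\kappa_a(D)|1-e^{ik\cdot\bar D}|^2 .
\end{equation}

We define decreasing factors $\G_j\supseteq\Cc_{K_j}$ of entropy at most $K_j^{-m}$, starting with $\G_0=\Cc_{K_0}$. Put $g_j=\E[h\mid\G_j]$ and $\Delta_j=g_j-g_{j+1}$. To obtain $\G_{j+1}$, apply Lemma \ref{L:encode} to $\Cc_{K^2}$, with this $M$, with $\phi=g_j-\E[h\mid\Cc_{K^2}]$, and with $\varepsilon=K^{-2}$. By Lemma \ref{L:osc}, $\|\phi\|\lesssim K^2$. The new entropy is at most $CK^{-2n}+CK^{5-4m}\log K\le K^{-2m}$, and $\av{\Delta_j,M\Delta_j}\lesssim1$.

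The spectral measure of $\Delta_j$ is dominated by that of $g_j$. Hence \eqref{E:partition} gives
\begin{equation}\label{E:increment}
\|\Delta_j\|^2\lesssim1+\sum_a\sum_D\bar\kappa_a(D)\|g_j(\cdot+\bar D)-g_j\|^2 .
\end{equation}

\textbf{Step 3: the walks control the increments.}
Write $g=g_j$, and let $\omega'$ be associated with $\G_j$. The points over $x$ at which $f_g$ and $f_g(\cdot+D)$ differ form an interval of length
\begin{equation}\label{E:interval}
I_D(x)=|g(x+\bar D)-g(x)-\nu\cdot D|.
\end{equation}
Increments of $g$ have mean zero, so $\E I_D^2\ge\|g(\cdot+\bar D)-g\|^2$. Let $X$ lie in the middle half of the interval. Either $f(X)\ne f(X+D)$, or $|u_g|\,|\zeta-g|\ge I_D/4$ at one of the points $X$ and $X+D$. Integrate this alternative against $\kappa_a'$. By independence, symmetry, and \eqref{E:profile},
\[
\sum_D\bar\kappa_a(D)\E I_D^2\lesssim\frac{\Xi}{q_{a,j+8}}\Phi_{V'_{a,j-b}}(g)+\Big\langle\sum_D\kappa_a'(X,X+D)|f(X)-f(X+D)|I_D\Big\rangle .
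\]

The last term is at most one. Indeed, without the factor $I_D$ it is $O(K^{-250})$ by Lemma \ref{L:kernel}(ii). With $I_D^2$ in place of $I_D$, it is $O(KT^3)$ by Lemma \ref{L:osc}, because $I_D\le\E[O_T\mid\G_j]+CT$. The Cauchy-Schwarz inequality gives the claim.

We may also replace $V'_{a,j-b}$ by $V_{a,j-b}$. Since $K_{j-b}^d\le K$, the error in $\Phi$ is $O(K^{4-m/2})$ by \eqref{E:local} and Lemma \ref{L:osc}. Set
\[
N_j=1+\max_a\frac{\Phi_{V_{a,j-b}}(g_j)}{q_{a,j-b}},\qquad\rho_j=\prod_a\frac{q_{a,j-b}}{q_{a,j+8}} .
\]
Then \eqref{E:increment} becomes $\|\Delta_j\|^2\lesssim\Xi\rho_jN_j$.

\textbf{Step 4: iteration.}
We have the pointwise bound
\begin{equation}\label{E:update}
|u_{g_{j+1}}|\,|\zeta-g_{j+1}|\le2|u_{g_j}|\,|\zeta-g_j|+2|\Delta_j|\one\{|\zeta-g_j|\le|\Delta_j|\}.
\end{equation}
The last term is $\G_j$-measurable. By \eqref{E:local}, its integral against $V_{a,j-b}$ is $4q_{a,j-b}\|\Delta_j\|^2+O(K^{4-m/2})$. The weights decrease, so $N_{j+1}\lesssim\Xi\rho_j^2N_j$.

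Now $N_0\lesssim K_0^2/q$, and telescoping gives $\prod_j\rho_j\le q^{-m(b+8)}$. Using \eqref{E:update} again without a weight, we obtain
\[
\Phi_1(g_{j_*})\lesssim K_0^2+\sum_{j<j_*}\|\Delta_j\|^2\lesssim\Xi^{j_*}K_0^2q^{-1-2m(b+8)}.
\]
Recall that $q\ge c\tau/\Xi$ and that $\Xi$ is a power of $\log\frac1\delta$. The proposition follows with $\G=\G_{j_*}$ and $g=g_{j_*}$.
\end{proof}

\subsection{Height increments}
A single further step, using walks in all horizontal directions, now gives flatness. What matters is that the exponent of $1/r$ below is less than one.

\begin{prop}\label{P:flat}
Let $\alpha,r\in(0,1)$. Suppose that, for each $i\le n$, there is a walk of deficit at most $\alpha r$ whose mean step has horizontal part $re_i/(4d\Lambda)$. Suppose that $A$ has excess at most $\alpha r$, that $\G$ has entropy at most $(\alpha r)^2$, and that $g$ is bounded and $\G$-measurable. Put $N=1+\Phi_1(g)$. Then, for all integers $s\ge1$ and all $i\le n$,
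\[
\E|h(se_i)-h(0)|\lesssim\alpha s+Nr^{-2/3}\log(2s).
\]
\end{prop}

\begin{proof}
Write $(k,\eta)$ for the frequencies dual to $(x,\zeta)$, and put $u=u_g$. We have
\begin{equation}\label{E:tail}
\|u\|^2\lesssim N,\qquad\av{|u|\one\{|\zeta-g|>y\}}\le N/y\quad(y>0).
\end{equation}
Fix a dyadic $T$, and set $H=C_3(\alpha T+Nr^{-2/3})$ with $C_3$ large. We claim that the spectral measure of $f-f_0$ gives mass at most $CH$ to the shell $\{1/(2T)<|k|_\infty\le1/T\}$.

By \eqref{E:tail}, we may replace $f$ by $f_g$. A vertical shift by $y$ changes $f_g$ by a field of squared norm $|y|$. Averaging over $y\in[0,2H]$ bounds the part of the shell where $|\eta|>1/H$. It remains to treat, for each $i$, the set
\[
\Sigma=\{|k_i|>1/(2T),\ |k|_\infty\le1/T,\ |\eta|\le1/H\}.
\]

Let $P$ be the $T$-step transition operator of the $i$th walk in the environment $\omega'$ associated with $\G$. By \eqref{E:cross}, \eqref{E:flux}, and \eqref{E:newenergy},
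\begin{equation}\label{E:leak}
\Big\langle\sum_YP(X,Y)|f(X)-f(Y)|\Big\rangle\lesssim T\alpha r .
\end{equation}
Let $\mathcal L=1-\E P$. This is a Fourier multiplier with symbol $1-\mathbf Ee^{i\vartheta}$. Here $\vartheta=k\cdot\bar D+\eta\,\nu\cdot D$, and $\mathbf E$ averages over the annealed law of $D=\gamma_T$.

\textbf{Step 1: the symbol has modulus at least $cr$ on $\Sigma$.}
The interval in \eqref{E:interval} has mean length at least $|\nu\cdot D|$. Remove a length $H/2$ from each end, and argue as in Step 3 of the previous proof. With \eqref{E:tail} and \eqref{E:leak}, this gives $\mathbf E(|\nu\cdot D|-H)_+\lesssim N/H+T\alpha r$. Hence
\[
H^{-1}\mathbf E\big[|\nu\cdot D|;\ |\nu\cdot D|>2H\big]\lesssim r/C_3 .
\]
On $\Sigma$ we have $|k\cdot\bar D|\le1$. If $|\nu\cdot D|\le2H$, then $|\vartheta|\le3$, and so $|\vartheta-\sin\vartheta|\lesssim1-\cos\vartheta$. It follows that
\[
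|\mathbf E\vartheta|\lesssim|1-\mathbf Ee^{i\vartheta}|+r/C_3 .
\]
On the other hand, $4d\Lambda|\mathbf E\vartheta|\ge T|k_i|r-T\alpha r/H\ge r/2-r/C_3$. This proves the bound when $C_3$ is large.

\textbf{Step 2: a resolvent estimate.}
Let $\mathcal A$ be the centered vertical average over a length $H$. Define
\[
\phi=\mathcal A(r+\mathcal L)^{-1}\mathcal Lf_g,\qquad\chi_0=(r+\mathcal L^*)^{-1}\phi,\qquad\chi=\mathcal A\chi_0 .
\]
The operator $r(r+\mathcal L)^{-1}$ is Markov, so $|\phi|\le2$ and $|\chi|\le2/r$. Both $f_g$ and $\chi$ are independent of $\omega'$. Therefore
\begin{equation}\label{E:resolvent}
\|\phi\|^2=\av{\mathcal Lf_g,\chi}=\av{(1-P)f,\chi}-\av{u,(1-P^*)\chi}.
\end{equation}
The first term on the right is $O(\alpha T)$ by \eqref{E:leak}.

The operator $P^*$ is also Markov. Hence $\E[|(1-P^*)\chi|^2\mid\G]\le\mathcal Ae$, where $e(X)=\mathbf E|\chi_0(X)-\chi_0(X-D)|^2$. The symbol of $\mathcal L$ has non-negative real part, so
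\[
\av e=2\av{\mathcal L\chi_0,\chi_0}\le\|\phi\|^2/r,\qquad\E\sup_\zeta\mathcal Ae(0,\zeta)\le\|\phi\|^2/(rH).
\]
Split the last term of \eqref{E:resolvent} according to whether $|\zeta-g|\le\sqrt H$. Use the second bound on that layer and the first bound off it. By \eqref{E:tail}, both parts are at most $CN^{1/2}r^{-1/2}H^{-1/4}\|\phi\|$. Thus
\[
\|\phi\|^2\lesssim\alpha T+N/(r\sqrt H)\lesssim H .
\]
By Step 1, the multiplier defining $\phi$ is bounded below in modulus on $\Sigma$. The field $\mathcal Lf_0$ contributes only at $k=0$. This proves the claim.

The frequencies with $|k|_\infty>1$ have bounded mass, since $\E O_1\lesssim1$. Summing over the shells, we find
\[
\|f(x+se_i,\zeta)-f(x,\zeta)\|^2\lesssim1+\sum_{T\text{ dyadic}}\min(1,s^2/T^2)(\alpha T+Nr^{-2/3}).
\]
The left side differs from $\E|h(se_i)-h(0)|$ by at most $2\av{|u_h|}\lesssim1$.
\end{proof}

\section{Existence of ground states}\label{S:existence}

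\subsection{Typical directions}
Let $\mu$ be the image of Lebesgue measure on $B$ under $\nabla\Gamma$, and put
\[
\mu_k(\xi)=\mu\{\theta\mid|\theta-\nabla\Gamma(\xi)|_\infty\le2^{-k}\},\qquad L_k(\xi)=\lceil2^k\mu_k(\xi)^{-4/5}\rceil .
\]

\begin{lemma}\label{L:directions}
There is an absolute $d_0$ such that the following holds if $d\ge d_0$ and $c_1>0$. Consider the $\xi\in B$ for which $\mu_k(\xi)\le2^{-c_1k}$ for all large $k$. For almost every such $\xi$ and all large $k$, we have $\mu_k\ge2^{-(n+1)k}$. Moreover, if $\ell$ is large enough, then:
\begin{itemize}
\item[(i)] $\E|h(se_i)-h(0)|\le2^{-k}k^{-5}L_k$ for $0\le s\le L_k$ and $i\le n$.
\item[(ii)] There are a factor of entropy at most $2^{-k}$ and a horizontal field $g$, measurable with respect to it, with $\E|h-g|\le\mu_k^{-1/10}$.
\end{itemize}
\end{lemma}

\begin{proof}
Partition the space of slopes into cubes $Q$ of side $2^{-k}$. The cubes with $\mu(Q)<k^{-2}\max(\mu(3Q),2^{-kn})$ have total mass $O(k^{-2})$.

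On a line parallel to $e_i$, the derivative $\partial_i\Gamma$ is monotone. Consider the points of the line where $\nabla\Gamma\in Q$ and where $\partial_i\Gamma$ drops by more than $\alpha:=2^{-k}k^{-6}$ over the next length $k^{-10}\mu(Q)$. Cutting the $i$th side of $Q$ into intervals of length $\alpha$ shows that these points have length $O(k^{-4}\mu(Q))$. Integrate over the lines, sum over $Q$, and apply the Borel-Cantelli lemma. For almost every $\xi$ and all large $k$, we get the lower bound on $\mu_k$, and also
\begin{equation}\label{E:deficit}
\Gamma(\xi)+r\partial_i\Gamma(\xi)-\Gamma(\xi+re_i)\le\alpha r
\end{equation}
for $r=k^{-12}\mu_k$. Twice differentiability gives \eqref{E:deficit} for $r=4^{-k}$ as well. Let $r$ be the larger of these two values. Flows with means above $\xi$ and $\xi+re_i$ give the walks required in Proposition \ref{P:flat}.

Next consider the set of $\xi_1\in B$ with $|\nabla\Gamma(\xi_1)-\nabla\Gamma(\xi)|_\infty\le2^{-k}$. It has volume $\mu_k$. By concavity, $\xi$ and any point in the closure of this set define a walk of deficit at most $\delta=C2^{-k}$. Choose $n$ points of the closure successively, each as far as possible from the affine span of $\xi$ and the earlier ones. These distances decrease, and their product is at least $2^{-n}\mu_k$. The product of the first $m$ is therefore at least $c\mu_k^{m/n}$.

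By the Cauchy-Binet formula, Proposition \ref{P:smooth} applies with $\tau=c\mu_k^{m/n}$. Choose $d_0$ so that $n\ge2m$ and $C_2m\log d\le n/100$ whenever $d\ge d_0$. With $\epsilon=c_1/100$, we obtain a factor of entropy at most $C2^{-20k}$ and a field $g$ with $N=1+\Phi_1(g)\le\mu_k^{-1/20}$. Since $\E|h-g|\le\av{|u_h|}+\av{|u_g|}\lesssim N$, this proves (ii).

For large $k$, the entropy is at most $(\alpha r)^2$, and $Nr^{-2/3}\le\mu_k^{-3/4}$. Also $\log(2L_k)\lesssim k$. Proposition \ref{P:flat} now bounds the left side of (i) by $C(2^{-k}k^{-6}L_k+k\mu_k^{-3/4})$. This proves (i), because $\mu_k$ decays exponentially.
\end{proof}

\subsection{Counting overlaps}

\begin{proof}[Proof of Theorem \ref{T:dimension}]
The points where a finite measure has lower local dimension zero form a set of Hausdorff dimension zero \cite[Proposition 2.3]{Fal}. The boundary of $W$ is covered by countably many graphs over balls such as $B$, in the $2d$ coordinate directions. By the hypothesis, we can therefore choose the coordinates, $B$, and $c_1$ so that Lemma \ref{L:directions} applies on a set of positive measure.

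Fix a large $k_0$ and a set $B_0\subseteq B$ of positive outer measure on which $\mu_k\le2^{-c_1k}$ and the conclusions of the lemma hold for all $k\ge k_0$. Let $k_1>k_0$. Constants below may depend on $k_0$ and $B_0$, but not on $k_1$ or on $\xi\in B_0$.

\textbf{Step 1: marked sites.}
For $\xi\in B_0$, take $\ell$ so large that the lemma applies for $k_0\le k\le k_1$ and the excess is at most $2^{-k_1}$. Let $g$ be given by (ii) with $k=k_1$, and let $\omega'$ be associated with its factor.

For each $k$ and $i$, let $\bar h(x)$ be the average of $h(x+se_i)$ over $0\le s<L_k$. By (i),
\[
\E|h-\bar h|\le2^{-k}k^{-5}L_k,\qquad\E|\bar h(e_i)-\bar h(0)|\le2^{-k}k^{-5}.
\]
Call $x$ \emph{good} if $|h(x)-g(x)|\le10\mu_{k_1}^{-1/10}$ and if, for all $i\le n$ and $k_0\le k\le k_1$,
\[
|h(x)-\bar h(x)|\le2^{-k}k^{-3}L_k,\qquad|\bar h(x+se_i)-\bar h(x)|\le2^{-k}k^{-3}s\quad(s\ge0).
\]
By Markov's inequality and the maximal ergodic theorem, $x$ is good with probability at least $1/2$. If $x$ and $x+se_i$ are both good, then
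\begin{equation}\label{E:good}
|h(x+se_i)-h(x)|\le2^{-k}k^{-3}(2L_k+|s|).
\end{equation}

Mark the top site of $A$ over each good $x$. Define the density $\mathcal Z_\xi(\omega)$ of marked sites by
\[
\E[\mathcal Z_\xi\Psi]=\av{\one\{X\text{ is marked}\}\Psi(\tau_X\omega')}.
\]
Then $1/2\le\E\mathcal Z_\xi\le1$. Since $g$ is independent of $\omega'$, we also have
\begin{equation}\label{E:sup}
\|\mathcal Z_\xi\|_\infty\lesssim\mu_{k_1}(\xi)^{-1/10}.
\end{equation}

\textbf{Step 2: two slopes.}
Let $\xi,\xi^*\in B_0$ have slopes $\theta,\theta^*$. Suppose that $|\theta_i-\theta^*_i|=|\theta-\theta^*|_\infty>2^{-k-1}$, where $k_0\le k\le k_1$. We claim that
\begin{equation}\label{E:overlap}
\E[\mathcal Z_\xi\mathcal Z_{\xi^*}]\lesssim|\theta-\theta^*|_\infty\big(L_k(\xi)+L_k(\xi^*)\big).
\end{equation}

Sample an environment $\omega$. Sample the marked interface for $\xi$ conditionally on $\omega'=\omega$. For each $j\in\Z$, independently sample the marked interface for $\xi^*$ conditionally on $\omega'=\tau_{je_d}\omega$, and translate it by $je_d$. By the definition of the densities, for every $x$,
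\[
\E[\mathcal Z_\xi\mathcal Z_{\xi^*}]=\sum_j\Pp(\text{the first interface and the $j$th translate share a marked site over }x).
\]
Average this over $x=se_i$, $0\le s<L$. At a shared marked site,
\[
\theta\cdot x+t+h(x)=\theta^*\cdot x+t^*+j+h^*(x).
\]
Both interfaces lie in slabs, so at most $|\theta_i-\theta_i^*|L+O(1)$ values of $j$ contribute as $L\to\infty$. For a given $j$, \eqref{E:good} shows that any two such columns are within distance $C(L_k(\xi)+L_k(\xi^*))$. Letting $L\to\infty$ proves \eqref{E:overlap}.

\textbf{Step 3: the second moment.}
Use \eqref{E:overlap} when the slopes differ by more than $2^{-k_1}$, and \eqref{E:sup} otherwise. We get $\E[\mathcal Z_\xi\mathcal Z_{\xi^*}]\lesssim\mathcal K(\xi,\xi^*)+\mathcal K(\xi^*,\xi)$, where
\[
\mathcal K(\xi,\xi^*)=1+\sum_{k=k_0}^{k_1}\mu_k(\xi)^{-4/5}\one\{|\theta-\theta^*|_\infty\le2^{-k}\}.
\]
For $\xi\in B_0$,
\[
\int_B\mathcal K(\xi,\xi^*)\,d\xi^*\le1+\sum_{k\ge k_0}\mu_k(\xi)^{1/5}\lesssim1 .
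\]
The function $\mathcal K$ is Borel, and for fixed $k_1$ it is bounded on $B_0\times B_0$. Sampling many independent points from the normalized trace of Lebesgue measure on $B_0$ gives a finite family on which the average of $\mathcal K$ is at most $C$. Let $\mathcal Z$ be the average of $\mathcal Z_\xi$ over this family. Then $\E\mathcal Z\ge1/2$ and $\E\mathcal Z^2\le C$.

\textbf{Step 4: conclusion.}
Let $\Omega_R$ be the following event. There is a set having $(0,e_d)$ as a boundary edge whose energy cannot be lowered by more than $1/R$ by changes in $[-R,R]^d$.

For any flow $z$, the gain from such a change is at most the sum of $J-z$ over the boundary edges meeting the box. For the interface associated with $\xi$, take $z$ with mean $(\xi,\Gamma(\xi))$. By \eqref{E:flux} and \eqref{E:newenergy},
\[
\E[\mathcal Z\one_{\Omega_R^c}]\lesssim R^{d+1}2^{-k_1/2}.
\]
Take $k_1$ so large that this is at most $1/4$. The Cauchy-Schwarz inequality then gives $\Pp(\Omega_R)\ge c$, uniformly in $R$.

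The events $\Omega_R$ decrease. On their intersection, a diagonal argument yields a ground state having $(0,e_d)$ as a boundary edge. Non-constant ground states thus exist with positive probability, and by ergodicity with probability one.
\end{proof}

\appendix

\section{Two lemmas on entropy}\label{A:entropy}

\subsection{Decoupling}
We use the following inequality of Marton \cite{Mar}; see also \cite{Sam}. Let $\mathsf P$ be a finite product of probability measures, and let $\mathsf Q$ be another law on the same space. Then there is a coupling of $\omega\sim\mathsf Q$ and $\omega'\sim\mathsf P$ such that
\[
\sum_X\E\big[\Pp(\omega'_X\ne\omega_X\mid\omega)^2\big]\le2\operatorname{KL}(\mathsf Q\,\|\,\mathsf P).
\]

\begin{lemma}\label{L:decouple}
Let $\G$ have entropy at most $s$. On a stationary extension of the probability space, there is a copy $\omega'$ of the environment, independent of $\G$, such that
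\[
\av{|F|\one\{\omega_X\ne\omega'_X\}}\le\sqrt{2s}\,\|F\|
\]
for all fields $F$ on the original space. Consequently, if $V\le1$ is a weight of range $r$, then
\begin{equation}\label{E:local}
\av{|F|\,|V-V'|}\lesssim r^d\sqrt s\,\|F\|.
\end{equation}
\end{lemma}

\begin{proof}
Condition on $t$, on the grid, and on the restriction to $[0,L)^n$ of the field generating $\G$. The mean relative entropy of the conditional law of $\omega$ is a mutual information, so it is at most $(s+o(1))L^n$. Apply Marton's inequality on $[0,L)^n\times[-L_1,L_1]$. Sample $\omega'$ there conditionally independently of all other data, and sample it independently elsewhere. Then $\omega'$ has the product law and is independent of the conditioning data. The Cauchy-Schwarz inequality gives the asserted bound, with $s+o(1)$ in place of $s$, for the average over the truncated columns.

Let $L_1\to\infty$, average the joint law over the action of $x\in[0,L)^n$, and take a weak limit as $L\to\infty$. The limit is stationary, and in it $\omega'$ is independent of $\G$. The bound passes to the limit because the original marginal is fixed and $\{\omega_X\ne\omega'_X\}$ is open.

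Finally, $V(X)=V'(X)$ unless the two environments differ within distance $Cr$ of $X$. Summing the bound over these translates gives \eqref{E:local}.
\end{proof}

\subsection{Encoding a small set of frequencies}

\begin{lemma}\label{L:encode}
Let $\G$ be a factor, and let $Z$ be a $\G$-measurable field with values in $\{0,1\}$ and $\av Z\le K$. Let $\phi$ be a real square-integrable field vanishing where $Z=0$. Let $M\ge0$ be an even trigonometric polynomial with mean at most $I$, and let $\varepsilon\in(0,1)$.

There is a factor $\G_1$, with $\G\subseteq\G_1\subseteq\sigma(\G,\phi)$, whose entropy exceeds that of $\G$ by at most
\[
CIK\varepsilon^{-2}\log\big(2+\varepsilon^{-2}\|\phi\|^2\sup M\big),
\]
and such that $\Delta=\phi-\E[\phi\mid\G_1]$ satisfies $\av{\Delta,M\Delta}\lesssim\varepsilon^2(1+\|\Delta\|^2)$. The same holds for horizontal fields, with $Z=K=1$.
\end{lemma}

\begin{proof}
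Use the grid to cut space into vertical cylinders whose side exceeds the degree of $M$. In each cylinder, restrict the convolution operator $M$ to the finite set $\{Z=1\}$. The resulting matrix is positive semi-definite, and its diagonal entries are at most $I$. Hence the mean number of eigenvalues above $\varepsilon^2$, per unit horizontal area, is at most $\bar n=IK\varepsilon^{-2}$. Let $\Pi$ be the projection on the corresponding eigenvectors. It is $\G$-measurable.

Round the coordinates of $\Pi\phi$ in an orthonormal eigenbasis to multiples of $\varepsilon(\bar n\sup M)^{-1/2}$, and adjoin these integers to $\G$. An integer variable with second moment $v$ has entropy at most $C\log(2+v)$. Concavity of the logarithm then gives the bound on the added entropy.

The projection $\Pi$ commutes with conditioning on $\G_1$. So $\|\Pi\Delta\|^2$ is at most the squared rounding error, which is at most $\varepsilon^2/\sup M$. Only adjacent cylinders interact through $M$. Since $M\ge0$, its quadratic form is at most $3^n$ times the sum of its restrictions to the cylinders. Therefore
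\[
\av{\Delta,M\Delta}\le3^n\big(\varepsilon^2\|\Delta\|^2+\|\Pi\Delta\|^2\sup M\big)\le3^n\varepsilon^2(\|\Delta\|^2+1).\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGP} A. Adhikari, R. Gheissari, and R. Peled, \emph{On the rigidity of sloped height functions in $d\ge3$ and non-crossing surfaces}, arXiv:2609.01499.

\bibitem{ACR} R. Alicandro, M. Cicalese, and M. Ruf, \emph{Domain formation in magnetic polymer composites: an approach via stochastic homogenization}, Arch. Ration. Mech. Anal. 218 (2015).

\bibitem{BGP} M. Bassan, S. Gilboa, and R. Peled, \emph{Non-constant ground configurations in the disordered ferromagnet}, arXiv:2309.06437.

\bibitem{BK} A. Bovier and C. K\"ulske, \emph{A rigorous renormalization group method for interfaces in random media}, Rev. Math. Phys. 6 (1994).

\bibitem{BEF} J. Bricmont, A. El Mellouki, and J. Fr\"ohlich, \emph{Random surfaces in statistical mechanics: roughening, rounding, wetting,\dots}, J. Stat. Phys. 42 (1986).

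\bibitem{CL} L. A. Caffarelli and R. de la Llave, \emph{Interfaces of ground states in Ising models with periodic coefficients}, J. Stat. Phys. 118 (2005).

\bibitem{CGN} A. Chambolle, M. Goldman, and M. Novaga, \emph{Plane-like minimizers and differentiability of the stable norm}, J. Geom. Anal. 24 (2014).

\bibitem{CT} A. Chambolle and G. Thouroude, \emph{Homogenization of interfacial energies and construction of plane-like minimizers in periodic media through a cell problem}, Netw. Heterog. Media 4 (2009).

\bibitem{Cor} A. C\'ordoba, \emph{The Kakeya maximal function and the spherical summation multipliers}, Amer. J. Math. 99 (1977).

\bibitem{DEHP} B. Dembin, D. Elboim, D. Hadas, and R. Peled, \emph{Minimal surfaces in random environment}, arXiv:2401.06768.

\bibitem{DZ} J. Ding and Z. Zhuang, \emph{Long range order for random field Ising and Potts models}, Comm. Pure Appl. Math. 77 (2024).

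\bibitem{Fal} K. Falconer, \emph{Techniques in Fractal Geometry}, Wiley, 1997.

\bibitem{FFS} D. S. Fisher, J. Fr\"ohlich, and T. Spencer, \emph{The Ising model in a random magnetic field}, J. Stat. Phys. 34 (1984).

\bibitem{IM} Y. Imry and S.-K. Ma, \emph{Random-field instability of the ordered state of continuous symmetry}, Phys. Rev. Lett. 35 (1975).

\bibitem{JL} J. Jiang and S. Lang, \emph{No roughening transition for the Ising model on $\Z^d$ with $d\ge4$}, arXiv:2611.27805.

\bibitem{Kes} H. Kesten, \emph{Surfaces with minimal random weights and maximal flows: a higher dimensional version of first-passage percolation}, Illinois J. Math. 31 (1987).

\bibitem{Kom} J. Koml\'os, \emph{A generalization of a problem of Steinhaus}, Acta Math. Acad. Sci. Hungar. 18 (1967).

\bibitem{Mar} K. Marton, \emph{A measure concentration inequality for contracting Markov chains}, Geom. Funct. Anal. 6 (1996).

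\bibitem{Mor} P. S. Morfe, \emph{Surface tension and $\Gamma$-convergence of Van der Waals-Cahn-Hilliard phase transitions in stationary ergodic media}, arXiv:1910.07682.

\bibitem{New} C. M. Newman, \emph{Topics in Disordered Systems}, Birkh\"auser, 1997.

\bibitem{OAI} OpenAI, \emph{No bigeodesics in planar first-passage percolation}, preprint, 2026, github.com/openai/math.

\bibitem{Sam} P.-M. Samson, \emph{Concentration of measure inequalities for Markov chains and $\Phi$-mixing processes}, Ann. Probab. 28 (2000).

\bibitem{Wehr} J. Wehr, \emph{On the number of infinite geodesics and ground states in disordered systems}, J. Stat. Phys. 87 (1997).

\end{thebibliography}

\end{document}
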